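\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cl}{cl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Strict Positivity and the Nevanlinna--Pick Problem\\ in Three or More Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
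\maketitle

\begin{abstract}
On the disc and the bidisc, a finite matrix inequality decides whether a Nevanlinna--Pick problem is solvable, and every solvable problem has a rational solution. We show that neither fact has a counterpart on the polydisc $\D^d$ when $d\ge3$. There is a solvable problem with nine nodes in $\D^3$ that has no rational solution, and the solvable problems with twenty nodes do not form a semialgebraic set. The second result comes from a Carath\'eodory--Fej\'er problem whose extremal constant is $\frac2\pi\sqrt{1-t^2}\arccos t$. For $d\ge4$, on both the polydisc and the ball, the admissible target values can fail to be semialgebraic even when the nodes are fixed. Some steps of the proofs resemble the strict positivity and approximation method of Fialkow and Nie for truncated moment problems.
\end{abstract}

\bigskip\noindent
{\bf Keywords:} Nevanlinna--Pick interpolation, Carath\'eodory--Fej\'er problem, polydisc, strict positivity, rational inner function, semialgebraic set

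\bigskip\noindent
{\bf AMS subject classifications:} 47A57, 32A70, 44A60, 14P10

\section{Introduction}

Let $\D$ be the open unit disc, $\T$ the unit circle, and $\B^d$ an open Euclidean ball in $\C^d$. For a domain $\Omega\subset\C^d$, let $\mc S(\Omega)$ be the set of holomorphic functions $F$ on $\Omega$ with $|F|\le1$. Given distinct {\it nodes} $\Lambda=(\lambda_1,\ldots,\lambda_N)$ in $\Omega$ and {\it targets} $y\in\C^N$, the {\it Nevanlinna--Pick problem} asks for $F\in\mc S(\Omega)$ such that
\begin{equation}\label{pick}
F(\Lambda):=(F(\lambda_1),\ldots,F(\lambda_N))=y .
\end{equation}
We collect the solvable data in the sets
\[
K_\Omega(\Lambda)=\{F(\Lambda):F\in\mc S(\Omega)\},\qquad
\mc N_N(\Omega)=\{(\Lambda,y):y\in K_\Omega(\Lambda)\}.
\]
The {\it Carath\'eodory--Fej\'er problem} prescribes Taylor coefficients instead. Call a finite set $A\subset\Z_+^d$ a {\it lower set} if it contains every $\beta\in\Z_+^d$ with $\beta\le\alpha$ coordinatewise for some $\alpha\in A$. For such $A$, put
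\[
\mc C(A)=\big\{(\partial^\alpha F(0)/\alpha!)_{\alpha\in A}:F\in\mc S(\D^d)\big\}.
\]
By Montel's theorem, the convex sets $K_\Omega(\Lambda)$ and $\mc C(A)$ are compact. In one and two variables, \eqref{pick} has the following solution (see also \cite{BT,AM02}).

\begin{theorem}[Pick \cite{Pick}; Agler, see \cite{AM99}]\label{thm:PA}
Let $d\le2$ and write $\lambda_i=(\lambda_i^1,\ldots,\lambda_i^d)$. Problem \eqref{pick} is solvable on $\D^d$ if and only if there are positive semidefinite matrices $\Gamma^1,\ldots,\Gamma^d$ with
\begin{equation}\label{agler}
1-y_i\bar y_j=\sum_{k=1}^d\big(1-\lambda_i^k\bar\lambda_j^k\big)\Gamma^k_{ij}\qquad(1\le i,j\le N).
\end{equation}
When it is solvable, it has a rational inner solution.
\end{theorem}

Finding an analogue of Theorem~\ref{thm:PA} for $d\ge3$ is a long-standing problem. Condition \eqref{agler} remains sufficient, and it remains necessary for $N\le3$ by work of Kosi\'nski \cite{Ko} and Knese \cite{Kn}. The three-point problem on the ball is treated in \cite{KZ}. For large $N$, the counterexamples to von Neumann's inequality in \cite{Var,CD} show that \eqref{agler} is not necessary, but they do not exclude some other finite criterion. The general criteria that are known, such as those in \cite{CLW,EPP}, involve infinitely many conditions or unknowns.

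To say what a finite criterion is, we use {\it semialgebraic} sets. These are the finite Boolean combinations of sets defined by real polynomial inequalities in the real and imaginary parts of the coordinates. Theorem~\ref{thm:PA} makes $\mc N_N(\D^d)$ semialgebraic for $d\le2$; for the bidisc, the semialgebraic nature of $K_{\D^2}(\Lambda)$ goes back to Cole and Wermer \cite{CW}. The same conclusion would follow from any criterion made of finitely many polynomial equations and matrix inequalities in the data and in finitely many auxiliary unknowns, convex or not. Thus two questions have to be answered before any extension of Theorem~\ref{thm:PA} can be expected.

\begin{quest}\label{q:main}
Let $d\ge3$. Does every solvable problem \eqref{pick} on $\D^d$ have a rational solution? Is $\mc N_N(\D^d)$ semialgebraic for every $N$?
\end{quest}

We know of no earlier answer to either part, for any $d\ge3$. Our main result answers both in the negative.

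\begin{theorem}\label{thm:main}
For $d\ge1$, the following are equivalent:
\begin{enumerate}
\item[(i)] $d\le2$;
\item[(ii)] every solvable Nevanlinna--Pick problem on $\D^d$ has a rational solution;
\item[(iii)] $\mc N_N(\D^d)$ is semialgebraic for every $N$;
\item[(iv)] $\mc C(A)$ is semialgebraic for every lower set $A\subset\Z_+^d$.
\end{enumerate}
For $d\ge3$, (ii) fails with $9$ nodes and (iii) fails for all $N\ge20$.
\end{theorem}

Behind the failure of (iii) and (iv) is an exact computation. In Theorem~\ref{thm:CF} we show that, for $0<t<1$,
\begin{equation}\label{ptb}
p_{t,b}=-\tfrac14(z_1^2-z_2^2)^2+\tfrac{it}2z_1z_2(z_1^2+z_2^2)+\tfrac b4z_3(z_1^2+z_2^2)^2
\end{equation}
is the fifth Taylor polynomial of a function in $\mc S(\D^3)$ exactly when $|b|\le\frac2\pi\sqrt{1-t^2}\arccos t$.

Theorem~\ref{thm:main} leaves room for a finite criterion that is tailored to each set of nodes. With one more variable we exclude this too, and we obtain corresponding results for the ball.

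\begin{theorem}\label{thm:fixed}
For $d\ge4$ there are $30$ nodes in $\D^d$, and $480$ nodes in $\B^d$, for which $K_\Omega(\Lambda)$ is not semialgebraic. Moreover, $\mc N_{160}(\B^3)$ is not semialgebraic.
\end{theorem}

These conclusions are stronger than the absence of a semidefinite representation. The latter was established for other convex sets by Scheiderer \cite{Sch} and Fawzi \cite{Faw}, and those sets are semialgebraic.

Our use of strict positivity and closures parallels the work of Fialkow and Nie \cite{FN} on truncated moment problems, where a convex set of representable data is studied through its closure. In that work, strict positivity survives perturbation and therefore places data in the interior \cite[Lemmas 2.1 and 2.3]{FN}. Boundary data are reached as limits \cite[Theorem 2.2]{FN}. A nonnegative polynomial annihilated by the data confines the problem to its zero set \cite[Proposition 2.7]{FN}.

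The same division occurs here. The targets that have polynomial solutions form a convex set with closure $K_{\D^d}(\Lambda)$, so they include every interior point. We choose boundary data that confine the problem to a subvariety. What remains free is a function of one variable with values in the intersection of two discs or two half-planes. In our first example, any rational function that meets these constraints can be perturbed to meet them strictly, so it is not extremal. In the others, the intersection is a fixed lens or sector, and the extremal function is a fractional power.

We use the Tarski--Seidenberg theorem \cite[Chapter 2]{BCR} without further comment. It says that a set defined from semialgebraic sets by a first-order formula is semialgebraic; this covers projections, closures and generated cones. We also use the standard fact that if a rational function is holomorphic in a domain, then its denominator in lowest terms has no zero there.

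Section~2 develops the positivity and approximation results. Section~3 treats the tridisc and proves Theorem~\ref{thm:main}. Section~4 treats fixed nodes and proves Theorem~\ref{thm:fixed}.

\section{Positivity, approximation, and tangent cones}

We start with the form of strict positivity that is needed throughout.

\begin{lem}\label{lem:strict}
Let $\rho,\psi$ be real continuous functions on a compact space, with $\rho\ge0$ and with $\psi>0$ on the zero set of $\rho$. Then there is $c>0$ such that $\rho+\eps\psi\ge c\eps$ for all small $\eps>0$.
\end{lem}

\begin{proof}
Choose $c>0$ with $\psi>c$ on the zero set of $\rho$. The inequality holds wherever $\psi\ge c$. On the compact set $\{\psi\le c\}$ the function $\rho$ has a positive lower bound, so it holds there for small $\eps$.
\end{proof}

Let $\mc O$ be the space of functions holomorphic near $\overline{\D}^d$. For nodes $\Lambda$ in $\D^d$, a monomial $\phi=z^\beta$, and a nonempty compact set $Z\subseteq\T^d$, define the closed convex cone
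\[
T_\phi(\Lambda,Z)=\cl\{H(\Lambda):H\in\mc O,\ \re(H/\phi)\ge0\text{ on }Z\}.
\]
The closure is unchanged if $H$ is required to be a polynomial with $\re(H/\phi)>0$ on $Z$. To see this, add a small multiple of $\phi$ to $H$ and truncate the Taylor series.

The radius of the ball plays no role in our statements. We take $\B^d=\{\sum|z_k|^2<d\}$, so that $\D^d\subseteq\B^d$ and $\T^d\subseteq\partial\B^d$.

\begin{theorem}\label{thm:cones}
(i) Let $\Omega=\D^d$ and let $\phi$ be any monomial, or let $\Omega=\B^d$ and $\phi=z_1\cdots z_d$. Then
\[
T_\phi(\Lambda,\T^d)=\cl\{s(\phi(\Lambda)-y):s\ge0,\ y\in K_\Omega(\Lambda)\}.
\]
(ii) Let $H_*\in\mc O$. Suppose that $\rho=\re(H_*/\phi)$ is nonnegative on $\T^d$, with nonempty zero set $Z$. Then
\[
T_\phi(\Lambda,Z)=\cl\{y-sH_*(\Lambda):s\ge0,\ y\in T_\phi(\Lambda,\T^d)\}.
\]
In particular, if $K_\Omega(\Lambda)$ is semialgebraic, then so are both cones.
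\end{theorem}

\begin{proof}
(i) If $F\in\mc S(\Omega)$ and $0<r<1$, then $H(z)=\phi(z)-F(rz)$ belongs to $\mc O$ and $\re(H/\phi)\ge0$ on $\T^d$. Letting $r\to1$ gives the inclusion $\supseteq$.

Conversely, let $H$ be a polynomial with $\re(H/\phi)>0$ on $\T^d$. We have
\[
1-|\phi-\eps H|^2=(1-|\phi|^2)+2\eps\re(H\bar\phi)-\eps^2|H|^2 .
\]
For the polydisc, apply Lemma~\ref{lem:strict} on $\T^d$. For the ball, apply it on $\overline{\B}^d$; there the arithmetic-geometric mean inequality gives $|\phi|\le1$, with equality only on $\T^d$. In both cases $\phi-\eps H\in\mc S(\Omega)$ for small $\eps>0$, so $H(\Lambda)$ lies in the set on the right.

(ii) The inclusion $\supseteq$ holds because $\rho=0$ on $Z$. If $H\in\mc O$ and $\re(H/\phi)>0$ on $Z$, then Lemma~\ref{lem:strict} gives $\re((H+H_*/\eps)/\phi)>0$ on $\T^d$ for small $\eps>0$. This proves the other inclusion.
\end{proof}

\begin{remark}
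By the Riesz extension and representation theorems, a real linear functional $L$ on $\C^N$ is nonnegative on $T_\phi(\Lambda,Z)$ if and only if there is a positive measure $\mu$ on $Z$ with $L(H(\Lambda))=\int\re(H/\phi)\,d\mu$ for all $H\in\mc O$. So part (ii) is the dual form of the statement that a functional annihilating $H_*$ has its representing measures on $Z$. This is the link with \cite[Proposition 2.7]{FN}. Only the form in Theorem~\ref{thm:cones} is used below.
\end{remark}

The next two propositions transfer semialgebraicity from one interpolation problem to another.

\begin{prop}\label{prop:confluent}
Let $A\subset\Z_+^d$ be a lower set with $N$ elements. If $\mc N_N(\D^d)$ is semialgebraic, then so is $\mc C(A)$.
\end{prop}

\begin{proof}
For small $\eps>0$ take the nodes $\Lambda_\eps=(\eps\beta)_{\beta\in A}$, and define $\Delta_\eps:\C^A\to\C^A$ by
\[
(\Delta_\eps y)_\alpha=\frac1{\alpha!\,\eps^{|\alpha|}}\sum_{\beta\le\alpha}(-1)^{|\alpha-\beta|}\binom\alpha\beta y_\beta .
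\]
If $y=F(\Lambda_\eps)$, this finite difference is an average of $\partial^\alpha F/\alpha!$ over the box $\prod_k[0,\eps\alpha_k]$. By Cauchy's estimates it differs from $\partial^\alpha F(0)/\alpha!$ by $O(\eps)$, uniformly for $F\in\mc S(\D^d)$. Since $\mc C(A)$ is closed, $c$ lies in $\mc C(A)$ if and only if for every $\delta>0$ there are $\eps\in(0,\delta)$ and $y$ with $(\Lambda_\eps,y)\in\mc N_N(\D^d)$ and $\|\Delta_\eps y-c\|<\delta$. This is a first-order condition.
\end{proof}

For $\zeta\in\C^d$ write $\zeta^2=(\zeta_1^2,\ldots,\zeta_d^2)$.

\begin{prop}\label{prop:ball}
Let $\Lambda$ consist of $N$ nodes in $\D^d$ with no zero coordinates, and let $\tilde\Lambda$ consist of the $2^dN$ points $\zeta$ with $\zeta^2\in\Lambda$. If $K_{\B^d}(\tilde\Lambda)$ is semialgebraic, then so is $K_{\D^d}(\Lambda)$. If $\mc N_{2^dN}(\B^d)$ is semialgebraic, then so is $\mc N_N(\D^d)$.
\end{prop}

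\begin{proof}
Put $\phi=z_1\cdots z_d$, and for $y\in\C^\Lambda$ define $Jy\in\C^{\tilde\Lambda}$ by $(Jy)_\zeta=\phi(\zeta)y_{\zeta^2}$. We claim that
\begin{equation}\label{J}
y\in T_1(\Lambda,\T^d)\iff Jy\in T_\phi(\tilde\Lambda,\T^d).
\end{equation}
For the forward implication, replace each approximating function $h$ by $\phi(z)h(z^2)$.

For the converse, take polynomials $H_n$ with $\re(H_n/\phi)\ge0$ on $\T^d$ and $H_n(\tilde\Lambda)\to Jy$. Average $H_n/\phi$ over the $2^d$ sign changes of the variables. Only the monomials of $H_n$ that are odd in every variable survive, so the average is $h_n(z^2)$ for a polynomial $h_n$. Then $\re h_n\ge0$ on $\T^d$ and $h_n(\Lambda)\to y$, which proves \eqref{J}.

The Cayley transform, applied to the functions $rF(rz)$ with $r<1$, gives
\begin{equation}\label{cayley}
K_{\D^d}(\Lambda)=\cl\Big\{\Big(\frac{y_j-1}{y_j+1}\Big)_{j=1}^N:y\in T_1(\Lambda,\T^d)\Big\}.
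\end{equation}
The first assertion follows from Theorem~\ref{thm:cones}(i), \eqref{J} and \eqref{cayley}.

These three descriptions are also first-order formulas when the nodes are variables. Hence, if $\mc N_{2^dN}(\B^d)$ is semialgebraic, so is the part of $\mc N_N(\D^d)$ where no node has a zero coordinate. Any nodes can be moved to that part by applying $z\mapsto(z-a)/(1-az)$ in each coordinate, for a suitable $a\in(-1,1)$. Quantifying over $a$ finishes the proof.
\end{proof}

\section{Interpolation on the tridisc}

Both examples in this section use the following observation. If $|z_1|=|z_2|\ne0$ and $z_1/z_2=e^{i\theta}$, then
\begin{equation}\label{cos}
\frac{z_1^2+z_2^2}{2z_1z_2}=\cos\theta\in[-1,1].
\end{equation}

\subsection{A solvable problem with no rational solution}

Our first lemma extends functions from two crossing planes without increasing the norm. Extension results of this kind for crossing discs appear in the work of Agler, Lykova and Young on the symmetrized bidisc \cite{ALY}.

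\begin{lem}\label{lem:cross}
Let $f_+,f_-\in\mc S(\D^2)$ satisfy $f_+(0,w)=f_-(0,w)$ for all $w$. Then there is $F\in\mc S(\D^3)$ with $F(\zeta,\pm\zeta,w)=f_\pm(\zeta^2,w)$.
\end{lem}

\begin{proof}
Let $c=(z_1^2+z_2^2)/(2z_1z_2)$ and
\[
F(z_1,z_2,w)=\tfrac{1+c}2f_+(z_1z_2,w)+\tfrac{1-c}2f_-(-z_1z_2,w).
\]
The difference $f_+(z_1z_2,w)-f_-(-z_1z_2,w)$ is divisible by $z_1z_2$, so $F$ is holomorphic. It has the required restrictions. By \eqref{cos}, $|F|\le1$ when $|z_1|=|z_2|\ne0$, and the maximum principle gives $|F|\le1$ on $\D^3$.
\end{proof}

Next we describe the restrictions to an axis of functions that equal the identity on the diagonal. Formula \eqref{left} below is taken from the known solution of the two-point problem on the bidisc \cite{AM02}. We verify the properties that we need.

\begin{lem}\label{lem:diag}
Let $\gamma\in\mc S(\D)$ be rational with $\gamma(0)=0$, and put $t=1-\gamma'(0)$. Consider the condition
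\begin{equation}\label{julia}
t\in[0,1]\quad\text{and}\quad|x-\gamma(x)|^2\le t\,(1-|\gamma(x)|^2)\quad\text{for all }x\in\T .
\end{equation}
(i) If $\gamma=f(0,\cdot)$ for a rational $f\in\mc S(\D^2)$ with $f(x,x)\equiv x$, then \eqref{julia} holds.\\
(ii) If \eqref{julia} holds with $t=0$, then $\gamma(x)\equiv x$. If it holds with $t=1$, then $\gamma\equiv0$.\\
(iii) If \eqref{julia} holds with $0<t<1$, then
\begin{equation}\label{gammaform}
\gamma(x)=\frac{(1-t)x}{1-tx\vartheta(x)}
\end{equation}
for a rational $\vartheta\in\mc S(\D)$, and equality holds in \eqref{julia} exactly where $|\vartheta(x)|=1$. In this case $\gamma=f(0,\cdot)$ for some $f\in\mc S(\D^2)$ with $f(x,x)\equiv x$.
\end{lem}

\begin{proof}
(i) The denominator of $f$ does not vanish at the origin. So for all but finitely many $x\in\T$ it is nonzero at both $(x,x)$ and $(0,x)$. Fix such an $x$.

On the closed bidisc near $(x,x)$, the modulus of $f$ is largest at $(x,x)$, where $f=x$. Therefore $\tau(x):=\partial_1f(x,x)$ and $1-\tau(x)=\partial_2f(x,x)$ are real and nonnegative. Julia's lemma, applied to $f(\cdot,x)$ at the boundary point $x$, gives
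\[
|x-\gamma(x)|^2\le\tau(x)(1-|\gamma(x)|^2).
\]
This is also true, trivially, if $f(\cdot,x)$ is constant. The rational function $\tau$ is holomorphic in $\D$, and it is real and bounded on $\T$. Hence it is constant, with value $1-\partial_2f(0,0)=t$. Continuity gives \eqref{julia} on all of $\T$.

(ii) Put $G(x)=\gamma(x)/x$. The inequality in \eqref{julia} says that $G(x)$ lies in the closed disc $D_t$ with diameter $[\frac{1-t}{1+t},1]$. By the maximum principle, $G(\overline\D)\subseteq D_t$. For $t=0$ this disc is the point $1$. For $t=1$ the value $G(0)=0$ lies on its boundary, so $G\equiv0$.

(iii) The map $\sigma\mapsto(1-t)/(1-t\sigma)$ carries $\overline\D$ onto $D_t$ and sends $0$ to $G(0)$. Schwarz's lemma now gives \eqref{gammaform} and the statement about equality. Put $a=1-x\vartheta(x)$, $b=1-z\vartheta(x)$, and
\begin{equation}\label{left}
f(z,x)=\frac{tza+(1-t)xb}{ta+(1-t)b}.
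\end{equation}
The denominator has positive real part on $\D^2$. Also $f(x,x)=x$ and $f(0,x)=\gamma(x)$. Since $a-b=(z-x)\vartheta$ and $za-xb=z-x$, the squared modulus of the denominator minus that of the numerator is
\[
t(1-|z|^2)|a|^2+(1-t)(1-|x|^2)|b|^2+t(1-t)(1-|\vartheta|^2)|z-x|^2\ge0 .
\]
Thus $f\in\mc S(\D^2)$.
\end{proof}

Let $W=\{\pm\frac12,\pm\frac i2\}$. For $s\in\R$, consider the following problem with nine nodes in $\D^3$:
\begin{equation}\label{nine}
\begin{gathered}
F(0,0,0)=s,\qquad F(0,0,w)=w/2\quad(w\in W),\\
F(\tfrac12,\tfrac12,\tfrac23)=F(-\tfrac12,-\tfrac12,\tfrac23)=\tfrac8{17},\qquad
F(\tfrac12,-\tfrac12,-\tfrac27)=F(-\tfrac12,\tfrac12,-\tfrac27)=0 .
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:nine}
There is a largest real number $s$ for which \eqref{nine} has a solution in $\mc S(\D^3)$. For this $s$, no solution is rational.
\end{theorem}

\begin{proof}
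We use the automorphisms of $\D$
\[
m_\pm(w)=\frac{2w\mp1}{2\mp w},\qquad\beta_\pm(y)=\frac{4y\mp1}{4\mp y}.
\]
They satisfy $m_\pm(\pm\frac12)=\beta_\pm(\pm\frac14)=0$ and
\begin{equation}\label{quarter}
m_+(\tfrac23)=m_-(-\tfrac27)=\beta_+(\tfrac8{17})=\beta_-(0)=\tfrac14 .
\end{equation}
Suppose that $g\in\mc S(\D)$ is rational and that $g(w)=w/2$ on $W$. Put $\gamma_\pm=\beta_\pm\circ g\circ m_\pm^{-1}$. Then $\gamma_\pm(0)=0$, and
\[
t_\pm:=1-\gamma_\pm'(0)=1-\tfrac45g'(\pm\tfrac12).
\]
Call $g$ {\it admissible} if both $\gamma_+$ and $\gamma_-$ satisfy \eqref{julia}. Equivalently, $t_\pm\in[0,1]$ and the two functions
\[
\Psi_\pm^g(w)=t_\pm\big(1-|\beta_\pm(g(w))|^2\big)-\big|m_\pm(w)-\beta_\pm(g(w))\big|^2
\]
are nonnegative on $\T$.

\medskip\noindent{\bf Step 1.} {\it If $F$ is a rational solution of \eqref{nine}, then $g=F(0,0,\cdot)$ is admissible.}

Define rational functions $f_\pm\in\mc S(\D^2)$ by
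\[
f_\pm(\zeta^2,w)=\tfrac12\big(F(\zeta,\pm\zeta,w)+F(-\zeta,\mp\zeta,w)\big),
\]
and put $\tilde f_\pm(z,x)=\beta_\pm(f_\pm(z,m_\pm^{-1}(x)))$. By \eqref{nine} and \eqref{quarter}, the function $x\mapsto\tilde f_\pm(x,x)$ fixes $0$ and $\frac14$. It is therefore the identity. Since $\tilde f_\pm(0,\cdot)=\gamma_\pm$, Lemma~\ref{lem:diag}(i) applies.

\medskip\noindent{\bf Step 2.} {\it If $g$ is admissible, then $0<t_\pm<1$, and each $\Psi^g_\pm$ has only finitely many zeros on $\T$.}

Suppose that $w\in\T$ and $|g(w)|=1$. The inequalities $\Psi_\pm^g(w)\ge0$ then force
\begin{equation}\label{touch}
g(w)=\beta_+^{-1}(m_+(w))=\beta_-^{-1}(m_-(w)).
\end{equation}
These two M\"obius maps are different, since their values at $0$ are $-\frac27$ and $\frac27$. So $|g|=1$ at no more than two points of $\T$. As $g$ is also nonconstant, Lemma~\ref{lem:diag}(ii) gives $0<t_\pm<1$.

Now suppose that one of the real analytic functions $\Psi_\pm^g$ vanishes identically on $\T$. In the corresponding formula \eqref{gammaform}, $x\vartheta(x)$ is then a Blaschke product of some degree $n\ge1$. It takes the value $1$ at $n$ distinct points of $\T$, and at each of them $|\gamma_\pm|=1$. Hence $n\le2$, and \eqref{gammaform} shows that $g$ has degree at most $2$.

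The numerator of $g(w)-w/2$ now has degree at most $3$ and vanishes on $W$, so $g(w)\equiv w/2$. This is impossible, because $|g|=1$ at $n\ge1$ points of $\T$.

\medskip\noindent{\bf Step 3.} {\it If $g$ is admissible and $g(0)$ is real, then \eqref{nine} is solvable with $s=g(0)$.}

By Step 2 and Lemma~\ref{lem:diag}(iii), there are $\tilde f_\pm\in\mc S(\D^2)$ with $\tilde f_\pm(x,x)=x$ and $\tilde f_\pm(0,\cdot)=\gamma_\pm$. The functions $f_\pm(z,w)=\beta_\pm^{-1}(\tilde f_\pm(z,m_\pm(w)))$ both restrict to $g$ on $z=0$. Lemma~\ref{lem:cross} extends them to $F\in\mc S(\D^3)$, and \eqref{quarter} shows that $F$ solves \eqref{nine}.

\medskip\noindent{\bf Step 4.} {\it If $g$ is admissible, then for small $\eps>0$ there is an admissible $g_\eps$ with $g_\eps(0)=g(0)+\eps$.}

Let $E\subset\T$ be the finite set where $\Psi_+^g\Psi_-^g=0$. Choose a polynomial $\eta$ such that
\[
\eta(0)=1,\qquad\eta|_W=0,\qquad\eta'(\pm\tfrac12)=-\tfrac54,\qquad
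\eta(w)=\begin{cases}0&\text{if }w\in E,\ |g(w)|<1,\\-g(w)&\text{if }w\in E,\ |g(w)|=1.\end{cases}
\]
Put $g_\eps=g+\eps\eta$. Its parameters are $t_\pm+\eps$, which lie in $(0,1)$ for small $\eps$. Uniformly on $\T$ we have an expansion
\[
\Psi_\pm^{g_\eps}=\Psi_\pm^g+\eps\psi_\pm+O(\eps^2),
\]
with $\psi_\pm$ continuous. At a point of $E$ where $|g|<1$, we have $\psi_\pm=1-|\beta_\pm(g)|^2>0$. At a point of $E$ where $|g|=1$, equation \eqref{touch} gives $\psi_\pm=2t_\pm|\beta_\pm'(g)|>0$.

By Lemma~\ref{lem:strict}, $\Psi_\pm^{g_\eps}>0$ on $\T$ for small $\eps>0$. This also implies $|g_\eps|<1$ on $\T$, so $g_\eps$ is admissible.

\medskip
To finish, note that $g(w)=w/2$ is admissible. Indeed, $\gamma_\pm(x)=2x/(5\pm2x)$ has the form \eqref{gammaform} with $t=\frac35$ and $\vartheta=\mp\frac23$. By Step 3, the compact set of real $s$ for which \eqref{nine} is solvable is nonempty, so it has a largest element. A rational solution for that value would, by Steps 1, 4 and 3, give a solution for a larger value.
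\end{proof}

\subsection{A transcendental extremal constant}

Fix $0<t<1$. Put $u=z_1z_2$ and $v=(z_1^2+z_2^2)/2$, and for $\mu\in\C$ let
\[
P_\mu(z_1,z_2)=u^2-v^2+ituv+\mu v^2 .
\]
The polynomial $p_{t,b}$ in \eqref{ptb} is obtained by substituting $\mu=bz_3$. Let $L$ be the lens $\{\mu:|\mu+it|<1,\ |\mu-it|<1\}$.

\begin{lem}\label{lem:lens}
We have $|P_\mu|\le1$ on $\D^2$ if and only if $\mu\in\overline L$.
\end{lem}

\begin{proof}
By \eqref{cos}, the values of $|P_\mu|$ on $\T^2$ are the numbers $|1+itc+\lambda c^2|$ with $c\in[-1,1]$, where $\lambda=\mu-1$. We have
\[
1-|1+itc+\lambda c^2|^2=c^2\big(-2\re\lambda-t^2-2tc\im\lambda-|\lambda|^2c^2\big).
\]
The second factor is concave in $c$. So the expression is nonnegative on $[-1,1]$ exactly when it is nonnegative at $c=\pm1$, that is, when $|\mu\pm it|\le1$.
\end{proof}

The lens has vertices $\pm r$ and angle $\pi\alpha$, where
\[
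r=\sqrt{1-t^2},\qquad\alpha=\tfrac2\pi\arccos t .
\]
The conformal map $g_t:\D\to L$ with $g_t(0)=0$ and $g_t'(0)>0$ is therefore given by
\[
\frac{r+g_t(w)}{r-g_t(w)}=\Big(\frac{1+w}{1-w}\Big)^\alpha,
\]
and $g_t'(0)=r\alpha$. We use the lower set with $20$ elements
\[
A_0=\{(j,k,0):j+k\le4\}\cup\{(j,0,1):j\le4\}\subset\Z_+^3 .
\]

\begin{theorem}\label{thm:CF}
For $0<t<1$ and $b\in\C$, the following are equivalent:
\begin{enumerate}
\item[(i)] some $F\in\mc S(\D^3)$ has fifth Taylor polynomial $p_{t,b}$;
\item[(ii)] some $F\in\mc S(\D^3)$ has the same Taylor coefficients as $p_{t,b}$ on $A_0$;
\item[(iii)] $|b|\le\frac2\pi\sqrt{1-t^2}\arccos t$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (iii), and let $g(w)=g_t(bw/(r\alpha))=bw+O(w^2)$. By Lemma~\ref{lem:lens}, the function $F=P_{g(z_3)}(z_1,z_2)$ satisfies (i). Clearly (i) implies (ii).

Assume (ii). The part of $F$ that is homogeneous of degree $4$ in $(z_1,z_2)$ is
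\[
F_4(z)=\frac1{2\pi}\int_0^{2\pi}F(e^{is}z_1,e^{is}z_2,z_3)e^{-4is}\,ds=\sum_{j=0}^4f_j(z_3)z_1^jz_2^{4-j}.
\]
It is bounded by $1$ on $\overline\D^2\times\D$. Hence $\Phi(\theta,w)=\sum_jf_j(w)e^{i(j-2)\theta}$ satisfies $|\Phi|\le1$ on $\R\times\D$. The prescribed coefficients give
\[
\Phi(\theta,0)=1-\cos^2\theta+it\cos\theta,\qquad f_4'(0)=b/4 .
\]

Let $\theta_0=\pm\pi/2$. Since $\Phi(\theta_0,0)=1$, the maximum principle gives $\Phi(\theta_0,w)=1$ for all $w$. Then $\re\Phi(\cdot,w)$ has a maximum at $\theta_0$, so the holomorphic function $\partial_\theta\Phi(\theta_0,\cdot)$ is purely imaginary. It is therefore constant.

Thus $\Phi(\cdot,w)-\Phi(\cdot,0)$ is a trigonometric polynomial of degree at most $2$ with double zeros at $\pm\pi/2$. It must equal $g(w)\cos^2\theta$, where $g=4(f_4-f_4(0))$. In other words, $F_4=P_{g(z_3)}(z_1,z_2)$, with $g(0)=0$ and $g'(0)=b$.

By Lemma~\ref{lem:lens} and the maximum principle, $g$ maps $\D$ into $L$. Schwarz's lemma for $g_t^{-1}\circ g$ gives $|b|\le r\alpha$.
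\end{proof}

\begin{example}
For $t=\frac35$ the bound in (iii) is $\frac45\alpha$, where $e^{i\pi\alpha}=(-7+24i)/25$. The only roots of unity in $\mathbb Q(i)$ are $\pm1$ and $\pm i$, so $\alpha$ is irrational. By the Gelfond--Schneider theorem, $\alpha$ is then transcendental, since otherwise $(-1)^\alpha$ would be transcendental. So a Carath\'eodory--Fej\'er problem on $\D^3$ with data in $\mathbb Q(i)$ can have a transcendental extremal value.\qed
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:PA} shows that (i) implies (ii) and (iii). Proposition~\ref{prop:confluent} shows that (iii) implies (iv).

Let $d=3$. Theorem~\ref{thm:nine} shows that (ii) fails with nine nodes. If $\mc C(A_0)$ were semialgebraic, then by Theorem~\ref{thm:CF} the function $\arccos$ would be semialgebraic on $(0,1)$. A nonzero polynomial $R$ would then satisfy $R(x,\cos x)=0$ on an interval, and hence on $\R$. By periodicity, $R(\cdot,c)$ would have infinitely many roots for each $c\in[-1,1]$, which forces $R=0$. So (iv) fails.

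By Proposition~\ref{prop:confluent}, $\mc N_{20}(\D^3)$ is not semialgebraic. It is a projection of $\mc N_N(\D^3)$ for each $N\ge20$, so those sets are not semialgebraic either.

For $d>3$, place all the data in $\D^3\times\{0\}$. Solutions restrict to $\D^3$, and they extend back as functions independent of the new variables. Restriction preserves rationality.
\end{proof}

The result can also be stated as a truncated moment problem. Call a probability measure on $\T^3$ {\it pluriharmonic} if its Fourier coefficients vanish outside $\Z_+^3\cup(-\Z_+^3)$.

\begin{cor}
The sequences $\big(\int\bar z^\nu\,d\mu\big)_{\nu\in\Z_+^3,\,|\nu|\le5}$ arising from pluriharmonic probability measures $\mu$ on $\T^3$ do not form a semialgebraic set.
\end{cor}

\begin{proof}
Poisson integration matches these measures with the holomorphic functions $h$ on $\D^3$ satisfying $\re h\ge0$ and $h(0)=1$ \cite[Chapter 2]{Ru}. Explicitly, $h=1+2\sum_{\nu\ne0}z^\nu\int\bar z^\nu\,d\mu$. The functions $F=(h-1)/(h+1)$ are precisely the members of $\mc S(\D^3)$ that vanish at $0$. Their Taylor coefficients of order at most $5$ are polynomials in the given moments. So semialgebraicity would make condition (i) of Theorem~\ref{thm:CF} semialgebraic in $(t,b)$, and we have seen that it is not.
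\end{proof}

\section{Interpolation with fixed nodes}

In this section the coordinates of $\D^4$ are $(z,u,v,w)$, and $\phi=z^3$. We use Theorem~\ref{thm:cones} to confine the positivity condition to a union of nine tori, and we then compute a section of the resulting cone.

\subsection{Nine discs and a nonnegative polynomial}

Let $a=i/2$, $p_1=1/2$ and $p_2=-1/2$. For $k=1,2$, let $m_k$ be the automorphism of $\D$ that fixes $p_k$ and sends $a$ to $\bar a$. It exists because $a$ and $\bar a$ are at the same hyperbolic distance from $p_k$. Let $m_3(z)=z$.

If two distinct automorphisms agree at a point of $\D$, then their difference has a simple zero there and no other zero in $\overline\D$. This follows by conjugating their quotient to a rotation. In particular, the three maps $m_k$ are distinct, and
\begin{equation}\label{triangle}
m_1-m_2,\quad m_1-m_3,\quad m_2-m_3\quad\text{vanish in $\overline\D$ only at}\quad a,\quad p_1,\quad p_2,
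\end{equation}
respectively, and these zeros are simple. With $\omega=e^{2\pi i/3}$, define
\[
\gamma_{kj}(z)=(z,m_k(z),\omega^jz)\quad(k=1,2,3;\ j=0,1,2),\qquad
Z=\bigcup_{k,j}\gamma_{kj}(\T)\times\T .
\]

\begin{lem}\label{lem:Z}
There is a polynomial $H_*$ such that $\re(H_*/z^3)$ is nonnegative on $\T^4$ and has zero set $Z$.
\end{lem}

\begin{proof}
Write $m_k=n_k/d_k$, where $n_k,d_k$ are polynomials of degree at most one and $d_k$ has no zero in $\overline\D$. Put $q(z,u)=\prod_k(d_k(z)u-n_k(z))$. On $\T^2$ we have $|q|^2=\sum_{|l|\le3}r_l(z)u^l$. Here each $r_l$ is a Laurent polynomial with exponents in $[-3,3]$, and $r_{-l}=\bar r_l$ on $\T$. The polynomial
\[
H_*=z^3\Big(r_0(z)+2\sum_{l=1}^3r_l(z)u^l\Big)+2(z^3-v^3)
\]
satisfies $\re(H_*/z^3)=|q|^2+|v^3-z^3|^2$ on $\T^4$.
\end{proof}

Let $dm$ be normalized Lebesgue measure on $\T$. If $b_1,\ldots,b_4\in\D$ are not necessarily distinct, and $f$ is holomorphic near $\overline\D$, then
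\begin{equation}\label{residue}
\int_\T\frac{f(z)\,dm(z)}{z^3\prod_l|z-b_l|^2}=\frac1{2\pi i}\int_\T\frac{f(z)\,dz}{\prod_l(z-b_l)(1-\bar b_lz)} .
\end{equation}
The right side is the sum of the residues at the points $b_l$. Put $\zeta_l=i^l/3$ for $l=1,\ldots,4$.

\begin{lem}\label{lem:rigid}
Let $f_n$ be holomorphic near $\overline\D^2$, with $\re(f_n(z,w)/z^3)\ge0$ on $\T^2$. If $f_n(\zeta_l,0)\to0$ for $l=1,\ldots,4$, then $f_n\to0$ locally uniformly in $\D^2$.
\end{lem}

\begin{proof}
Let $\rho_n=\re(f_n/z^3)$, and let $M_n$ be its mean over $\T^2$. Integrating first in $w$ and then using \eqref{residue}, we see that the mean of $\rho_n/\prod_l|z-\zeta_l|^2$ tends to $0$. Since $\rho_n\ge0$, it follows that $M_n\to0$. Every Fourier coefficient of $\rho_n$ has modulus at most $M_n$.

Write $f_n=\sum c_{jk}z^jw^k$, with $c_{jk}=0$ for negative indices. The Fourier coefficient of $\rho_n$ at $(j-3,k)$ is $\frac12(c_{jk}+\bar c_{6-j,-k})$. Put
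\[
Q_n(z)=\tfrac12\sum_{j=0}^6(c_{j0}-\bar c_{6-j,0})z^j .
\]
All Taylor coefficients of $f_n-Q_n$ then have modulus at most $2M_n$. So $f_n-Q_n\to0$ locally uniformly, and $Q_n(\zeta_l)\to0$.

Since $Q_n(z)=-z^6\overline{Q_n(1/\bar z)}$, we also have $Q_n(1/\bar\zeta_l)\to0$. Thus the polynomials $Q_n$, of degree at most $6$, tend to $0$ at eight distinct points. Hence $Q_n\to0$.
\end{proof}

\subsection{A section of the tangent cone}

The discs $\gamma_{10}$ and $\gamma_{20}$ meet at $e=(a,\bar a,a)$. Let $I$ be the set of the seven other index pairs $(k,j)$. We take $\Lambda$ to be the $30$ distinct nodes
\[
(\gamma_{kj}(\zeta_l),0)\quad\big((k,j)\in I,\ 1\le l\le4\big),\qquad(e,0),\qquad(e,\tfrac12),
\]
listed in this order. For $k=1,2$ put $\kappa_k=a^2(a-p_k)(1-p_ka)$, so that
\[
\kappa_1=\frac{3-5i}{32},\qquad\kappa_2=\frac{-3-5i}{32}.
\]
Let $S$ be the closed sector $\{\xi\in\C:\re(\xi/\kappa_1)\ge0,\ \re(\xi/\kappa_2)\ge0\}$.

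\begin{prop}\label{prop:section}
The vector $(0,\ldots,0,y_0,y_1)\in\C^{30}$ belongs to $T_\phi(\Lambda,Z)$ if and only if there is a holomorphic map $g:\D\to S$ with $g(0)=y_0$ and $g(\frac12)=y_1$.
\end{prop}

\begin{proof}
Suppose first that the vector lies in the cone. Then it is a limit of vectors $H_n(\Lambda)$, where $H_n$ is a polynomial with $\re(H_n/z^3)\ge0$ on $Z$. Put
\[
f_n^{kj}(z,w)=H_n(\gamma_{kj}(z),w),\qquad g_n(w)=H_n(e,w).
\]
By Lemma~\ref{lem:rigid}, $f_n^{kj}\to0$ locally uniformly for each $(k,j)\in I$.

Fix $k\in\{1,2\}$. The way the discs meet gives
\[
f_n^{k0}(p_k,w)=f_n^{30}(p_k,w),\qquad f_n^{k0}(0,w)=f_n^{k1}(0,w),\qquad\sum_{j=0}^2\omega^j\,\partial_zf_n^{kj}(0,w)=0 .
\]
The last identity holds because, by the chain rule, $\partial_zf_n^{kj}(0,w)$ is an affine function of $\omega^j$. Therefore $f_n^{k0}(p_k,w)$, $f_n^{k0}(0,w)$ and $\partial_zf_n^{k0}(0,w)$ all tend to $0$ locally uniformly for $w\in\D$.

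Now define
\[
h_{n,k}(w)=\int_\T\frac{f_n^{k0}(z,w)\,dm(z)}{z^3|z-p_k|^2|z-a|^2}.
\]
This polynomial has nonnegative real part on $\T$, and hence on $\D$. Apply \eqref{residue} with the points $0,0,p_k,a$. The residues at $0$ and $p_k$ tend to zero, so
\begin{equation}\label{hn}
h_{n,k}-\frac{g_n}{(1-|a|^2)\kappa_k}\longrightarrow0\quad\text{locally uniformly in }\D .
\end{equation}
Since $g_n(0)\to y_0$, the numbers $h_{n,1}(0)$ are bounded. Functions of nonnegative real part that are bounded at $0$ are locally bounded. So the $g_n$ are locally bounded, and a subsequence converges to a holomorphic function $g$. By \eqref{hn}, $g$ takes values in $S$. Also $g(0)=y_0$ and $g(\frac12)=y_1$.

For the converse we construct one function $H_0$ and multiply it by $g$. For $k=1,2$ put
\[
E_k(z)=\frac{(z-p_k)(1-p_kz)}{(a-p_k)(1-p_ka)},\qquad G_k(z)=\frac{E_k(z)}{m_k(z)-z}.
\]
By \eqref{triangle}, each $G_k$ is holomorphic near $\overline\D$, and $G_1(a)=G_2(a)=1/(\bar a-a)$. Using \eqref{triangle} again, we see that
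\[
H_0(z,u,v)=\frac{z^2+zv+v^2}{3a^2}\,(u-z)\Big(G_1(z)+(u-m_1(z))\frac{G_2(z)-G_1(z)}{m_2(z)-m_1(z)}\Big)
\]
is holomorphic near $\overline\D^3$.

This function vanishes on the seven discs indexed by $I$. For $k=1,2$ we have $H_0(\gamma_{k0}(z))=z^2E_k(z)/a^2$. Hence $H_0(e)=1$, and
\[
\frac{H_0(\gamma_{k0}(z))}{z^3}=\frac{|z-p_k|^2}{\kappa_k}\qquad(z\in\T).
\]
So if $g:\D\to S$ is holomorphic and $0<r<1$, the function $H=g(rw)H_0(z,u,v)$ belongs to $\mc O$ and satisfies $\re(H/z^3)\ge0$ on $Z$. As $r\to1$, the vectors $H(\Lambda)$ tend to $(0,\ldots,0,g(0),g(\frac12))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Suppose that $K_{\D^4}(\Lambda)$ is semialgebraic. By Theorem~\ref{thm:cones} and Lemma~\ref{lem:Z}, so is $T_\phi(\Lambda,Z)$.

The rotated sector $iS$ is $\{\xi:5\re\xi\ge3|\im\xi|\}$. Its opening is $\pi\alpha$, where $0<\alpha<1$ and $e^{i\pi\alpha}=(-8+15i)/17$. This number is not a root of unity, so $\alpha$ is irrational. Take $y_0=-i$ in Proposition~\ref{prop:section}. By Schwarz's lemma, the possible values of $iy_1$ form the set
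\[
X=\{f(\tau):|\tau|\le\tfrac12\},\qquad f(\tau)=\Big(\frac{1+\tau}{1-\tau}\Big)^\alpha .
\]
Thus $X$ is semialgebraic, and its boundary lies in a curve $R(\xi,\bar\xi)=0$, where $R$ is a nonzero polynomial.

On the circle $|\tau|=\frac12$, near the point $\tau=\frac12$, we have $\overline{f(\tau)}=f^*(\tau)$, where
\[
f^*(\tau)=\Big(\frac{4\tau+1}{4\tau-1}\Big)^\alpha .
\]
Hence $R(f(\tau),f^*(\tau))=0$ for all complex $\tau$ near $\frac12$. Continue this identity $n$ times around the circle $|\tau-1|=\frac12$. This multiplies $f$ by $e^{-2\pi in\alpha}$ and leaves $f^*$ unchanged.

Because $\alpha$ is irrational, $R(\cdot,f^*(\tau))$ has infinitely many roots for each such $\tau$. Since $f^*$ is not constant, $R=0$, a contradiction. So $K_{\D^4}(\Lambda)$ is not semialgebraic.

An automorphism of $\D^4$ makes all coordinates of the nodes nonzero. Proposition~\ref{prop:ball} then gives $2^4\cdot30=480$ nodes in $\B^4$. For $d>4$, place the nodes in a four-dimensional coordinate section, which is a holomorphic retract of the polydisc or ball. Finally, Proposition~\ref{prop:ball} and Theorem~\ref{thm:main} show that $\mc N_{160}(\B^3)$ is not semialgebraic.
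\end{proof}

We have not tried to minimize the numbers of nodes. On the polydisc at least four are needed, by \cite{Ko,Kn}. Our methods also leave two low-dimensional cases undecided.

\begin{quest}
Is there a fixed set of distinct nodes $\Lambda$ in $\D^3$ for which $K_{\D^3}(\Lambda)$ is not semialgebraic? Is $\mc N_N(\B^2)$ semialgebraic for every $N$?
\end{quest}

\end{document}
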